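\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\II}{I\!I}

\title{Complete pseudospherical surfaces of class $C^{1,1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By the theorems of Hilbert and Efimov, the hyperbolic plane has no isometric immersion of class $C^2$ into $\R^3$. In this paper we show that the obstruction disappears in class $C^{1,1}$. We construct a proper isometric embedding of the whole hyperbolic plane into $\R^3$ whose derivative is locally Lipschitz. We also construct an isometric immersion whose principal curvatures are bounded by $255$. Both surfaces are smooth outside a locally finite union of asymptotic curves. They are assembled from pieces of the integrable surfaces which belong to one of the almost split real forms of the twisted $\mathfrak{sl}(2,\mathbb C)$ loop algebra.
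\end{abstract}

\maketitle

\section{Introduction}
The aim of this paper is to realize the whole hyperbolic plane $H^2$ as a surface in $\R^3$ with a Lipschitz continuous Gau{\ss} map, by joining infinitely many pieces of smooth surfaces of constant negative curvature.

In \cite{Kob}, Kobayashi attached a class of integrable surfaces to each of the seven real forms of the twisted loop algebra $\Lambda\mathfrak{sl}(2,\mathbb C)_\sigma$, and gave one local Weierstra{\ss} type representation for all of them. The class $(S,3)$ of his list consists of the surfaces of constant negative Gau{\ss}ian curvature in $\R^3$, see also \cite{Toda}. For this class the loop group factorization is global \cite{Brander}, and yet it never produces a complete immersed surface. Indeed, Hilbert \cite{Hilbert} proved that $H^2$ has no smooth isometric immersion into $\R^3$. Efimov \cite{Efimov} proved that no complete surface of class $C^2$ has curvature $K\le -1$, see also \cite{Milnor}. Complete smooth surfaces of negative curvature do exist when $K$ decays suitably \cite{Hong}.

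At low regularity there is no obstruction. The theorem of Nash and Kuiper \cite{Nash,Kuiper} gives isometric embeddings of $H^2$ of class $C^1$. For compact disks, convex integration reaches $C^{1,\alpha}$ with $\alpha<1/5$ \cite{DIS}, and more recently $\alpha<1/3$ \cite{CHI}. These constructions give no bound on the second fundamental form. The class $C^{1,1}$, in which the second fundamental form is locally bounded and the Gau{\ss} equation holds almost everywhere, has been studied by other methods. Compensated compactness gives $C^{1,1}$ immersions of certain negatively curved metrics, and of parts of $H^2$ \cite{CSW,Li}. Dorfmeister and Sterling \cite{DS} extended the loop group method to surfaces of low differentiability. Rozendorn showed that Efimov's theorem fails if isolated branch points of the Gau{\ss} map are allowed, by an example whose curvature is not constant, see \cite{Roz}.

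The work closest to ours is that of Gemmer, Sharon, Shearman and Venkataramani \cite{GV,GSSV,SV}. They join Chebyshev nets along asymptotic curves and insert branch points repeatedly. In this way they obtain $C^{1,1}$ isometric immersions of hyperbolic disks of any radius $R$. They present evidence that the largest principal curvature of their surfaces grows like $\exp(c\sqrt R)$, compared with $\exp(cR)$ in the absence of branch points. We take from them both the joining of nets and the insertion of branch points. Chebyshev nets with singular vertices are also constructed in \cite{Masson}.

In this paper we prove the following two statements. First, \emph{$H^2$ has an isometric immersion into $\R^3$ of class $C^{1,1}$ whose principal curvatures are bounded by $255$} (Theorem \ref{thm:bounded}). So the curvature need not grow with the radius at all. Second, \emph{$H^2$ has a proper isometric embedding into $\R^3$ of class $C^{1,1}_{\rm loc}$} (Theorem \ref{thm:embedded}). In particular $H^2$ embeds isometrically in class $C^{1,\alpha}_{\rm loc}$ for every $\alpha\le 1$, and the hypothesis $C^2$ in the theorem of Hilbert and Efimov is sharp even for properly embedded surfaces of constant curvature. As far as we know, neither statement has been proved before.

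The two constructions meet different difficulties. A branch point lowers the angle between the asymptotic directions, but it leaves behind a jump of this angle which persists along an infinite asymptotic curve. For the first theorem we find a rule for placing branch points under which the jumps cannot build up. For the second theorem we insert very many straight rays at each stage. The surface then stays close to a ruled surface, and its tangent planes turn at a bounded rate. This preserves embeddedness, much as fine corrugations do in the work of Nash and Kuiper, although here the metric is exact at every stage.

More precisely, in Section \ref{sc:Pre} we recall Chebyshev nets and show how a tiling of $H^2$ by such nets determines an isometric immersion, Theorem \ref{thm:glue}.

In Section \ref{sc:Bounded} we construct the immersion with bounded principal curvatures. A class of sectors is defined in Section \ref{subsc:adm}, and in Section \ref{subsc:subdiv} it is shown to be closed under subdivision. In Section \ref{subsc:exhaust} we prove that the resulting tiles exhaust $H^2$.

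In Section \ref{sc:Embedded} we construct the embedding. Section \ref{subsc:polar} describes nets in polar coordinates, Section \ref{subsc:extend} extends a surface over an annulus of fixed width, and Section \ref{subsc:emb} shows that the extension can be kept embedded.

In Appendix \ref{sc:App} we collect the basic results on the Goursat problem and on the fundamental theorem of surface theory.

\section{Preliminaries}\label{sc:Pre}
In this section we reduce the construction of isometric immersions to a tiling problem in $H^2$.

Throughout, $H^2$ is oriented and has curvature $-1$, and $J$ is the rotation by $\pi/2$ in its tangent planes. We fix polar coordinates $(t,\sigma)$ about a point $o$, call $t$ the \emph{radius}, and put $D_\tau=\{t<\tau\}$ for $0<\tau\le\infty$. A piecewise smooth curve has finitely many break points and is smooth up to them.

\subsection{Sectors and Chebyshev nets}
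In this subsection we introduce the pieces from which our surfaces are made.

\begin{Definition}
A \emph{sector} $S$ consists of two piecewise smooth unit speed curves $\gamma_1,\gamma_2:[0,\infty)\to H^2$ with the same initial point, together with an orientation of $H^2$ in which all angles belonging to $S$ are measured. The curves are the \emph{sides} of $S$, and they carry opposite \emph{colours} $+$ and $-$. Their initial point is the \emph{vertex}.
\end{Definition}

We do not assume that the sides are disjoint. By Theorem \ref{thm:Goursat} there is a unique map $P:[0,\infty)^2\to H^2$, the \emph{net} of $S$, such that $P(x,0)=\gamma_1(x)$, $P(0,y)=\gamma_2(y)$, and the vectors $X=P_x$, $Y=P_y$ satisfy
\begin{equation}\label{eq:net}
|X|=|Y|=1,\qquad \nabla_yX=\nabla_xY=0.
\end{equation}
The coordinate lines through the break points cut the quadrant into closed \emph{cells}. The map $P$ is continuous, and smooth on each cell. Inequalities between discontinuous quantities are always meant for all one-sided values. The angle $\omega$ from $X$ to $Y$ satisfies Hazzidakis' formula
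\begin{equation}\label{eq:Haz}
\omega(x,y)=\omega(x,0)+\omega(0,y)-\omega(0,0)+\int_0^x\!\!\int_0^y\sin\omega .
\end{equation}
The $x$-curves of the net get the colour of $\gamma_1$, and the $y$-curves that of $\gamma_2$.

A \emph{tile} is the restriction $R=P|_U$ to a finite union $U$ of rectangles $[0,x]\times[0,y]$ on which $0<\inf\omega\le\sup\omega<\pi$. A \emph{coloured chain} is a sum of oriented arcs, each with a colour. Two coloured chains are equal if, for each colour, they agree as currents. The boundary $\partial R$ is the coloured chain $P|_{\partial U}$, oriented so that the tile lies on its left. We put $\partial S=\gamma_1-\gamma_2$ if $S$ is positively oriented, and $\partial S=\gamma_2-\gamma_1$ otherwise.

\begin{Definition}
A \emph{subdivision} of $S$ consists of a tile $R$ in the net of $S$ and finitely many sectors $S_j$, the \emph{children} of $S$, such that
\begin{equation}\label{eq:subdiv}
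\partial S=\partial R+\sum_j\partial S_j .
\end{equation}
The \emph{star} of order $2n$ is the family of the $2n$ positively oriented sectors between consecutive rays $\sigma=j\pi/n$, where the $j$-th ray has the colour $(-1)^j$.
\end{Definition}

The boundaries of the sectors of a star add up to zero.

\subsection{Isometric immersions from tilings}
In this subsection we join tiles into a surface, and give a criterion for tiles to move away from $o$.

\begin{Theorem}\label{thm:glue}
Let $\{R_j\}$ be a family of tiles with the following properties:
\begin{enumerate}
\item Each compact subset of $D_\tau$ meets only finitely many tiles.
\item $\sum_j\partial R_j=0$ in $D_\tau$.
\item Almost every point near $o$ is covered exactly once.
\end{enumerate}
Then almost every point of $D_\tau$ is covered exactly once. Let $E$ be the endomorphism field which is $+1$ on the coordinate direction of colour $+$, and $-1$ on that of colour $-$. There is an isometric immersion $f:D_\tau\to\R^3$ of class $C^{1,1}_{\rm loc}$ with shape operator $JE$, unique up to a rigid motion. It is smooth inside each cell, and its principal curvatures have absolute values $\tan(\omega/2)$ and $\cot(\omega/2)$.
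\end{Theorem}

\begin{proof}
Let $n(p)$ be the total number of preimages of $p$. The Jacobian of a tile has a fixed sign. Hence, for every compactly supported $1$-form $\varphi$ on $D_\tau$, Stokes' theorem gives $\int n\,d\varphi=\sum_j\int_{\partial R_j}\varphi=0$. So $n$ is constant almost everywhere, and $n=1$ by (3). Thus $E$ is well defined almost everywhere, and it is locally bounded by (1).

Since $\operatorname{tr}E=0$ and $\det E=-1$, the field $JE$ is symmetric with determinant $-1$. This is the Gau{\ss} equation. The eigenvectors of $JE$ are $X\pm Y$, and the eigenvalues have the stated absolute values.

On a cell, $E\circ dP=\pm(X\,dx-Y\,dy)$ is covariantly closed by \eqref{eq:net}. Let $V$ be a compactly supported vector field. Along an arc $\gamma$ of colour $\pm$, the $1$-form $\langle V,E\rangle$ takes the value $\pm\langle V,\dot\gamma\rangle$. So the edges between cells of one tile cancel in Stokes' theorem, and by (2)
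\[
\int\langle\nabla V\wedge E\rangle=\sum_j\int_{\partial R_j}\langle V,E\rangle=0 .
\]
As $J$ is parallel, $JE$ satisfies the Codazzi equation in the sense of distributions. Now apply Theorem \ref{thm:Mardare}.
\end{proof}

Fix $0<\omega_*<\pi/2$ and put $c=\cos\omega_*$ and $u=\cosh t$. A unit vector $V$ is called \emph{outward} if $du(V)\ge c\sinh t$. Away from $o$, this says that $V$ makes an angle at most $\omega_*$ with $\partial_t$. A unit speed curve is outward if all its tangent vectors are, and then $\dot t\ge c$.

\begin{Lemma}\label{lem:outward}
A geodesic ray with an outward initial vector is outward. If the sides of a sector are outward and $0<\omega\le\omega_*$ on $[0,x_*]\times[0,y_*]$, then on this rectangle $X$, $Y$ and all unit vectors between them are outward, and
\begin{equation}\label{eq:radius}
t(x,y)\ge t(0,0)+c(x+y).
\end{equation}
\end{Lemma}

\begin{proof}
The Hessian of $u$ is $u\langle\,,\rangle$. Along a geodesic, the derivative of $\dot u-c\sinh t$ is therefore $u(1-c\dot t)\ge0$. In the net, \eqref{eq:net} gives
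\[
\partial_y\bigl(du(X)-c\sinh t\bigr)=u(\cos\omega-c\,t_y)\ge0,
\]
and likewise for $Y$. A unit vector between $X$ and $Y$ is $pX+qY$ with $p,q\ge0$ and $p+q\ge1$, so it is outward too.
\end{proof}

Both of our constructions start from a star and use only outward tiles. By \eqref{eq:radius}, condition (3) of Theorem \ref{thm:glue} then follows from condition (1): near $o$ we see only the corners of the tiles of the star.

\section{Isometric immersions with bounded principal curvatures}\label{sc:Bounded}
In this section we tile $H^2$ by nets whose angles stay between $\theta$ and $\omega_*$, where
\[
\theta=\pi/400,\qquad \omega_*=195\,\theta<\pi/2 .
\]

\subsection{Admissible sectors}\label{subsc:adm}
In this subsection we define a class of sectors and choose a tile in each of them.

Let the first side of $S$ be a geodesic. Then $\omega(x,0)$ is constant, and \eqref{eq:Haz} becomes
\begin{equation}\label{eq:profile}
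\omega(x,y)=\theta\bigl(g(y)+a(x,y)\bigr),\qquad a(x,y)=\frac1\theta\int_0^x\!\!\int_0^y\sin\omega .
\end{equation}
We call $g(y)=\omega(0,y)/\theta$ the \emph{profile} of $S$, and take it to be continuous from the right.

\begin{Definition}\label{def:adm}
A sector is \emph{admissible} if its sides are outward, its first side is a geodesic, and its profile equals $1$ on some interval $[\ell,\infty)$ and is of one of the following types.
\begin{enumerate}
\item[(0)] $\ell=0$.
\item[(1)] For some $k\in[4,100]$, the profile increases on $[0,\ell)$ from a value in $[1,k-1]$ to $k+1$.
\item[(2)] For some $k\in[4,100]$, $m\in[1,3)$ and $\ell_1\in(0,\ell)$, the profile increases on $[0,\ell_1)$ from $k-1$ to $k+m$, and on $[\ell_1,\ell)$ from $m$ to $5$. Moreover
\begin{equation}\label{eq:slope}
g'(y'')\le3g'(y')\qquad\text{for }0<y'<\ell_1<y''<\ell .
\end{equation}
\end{enumerate}
The intervals of increase are called \emph{teeth}. On each tooth, $g$ is required to be smooth, strictly increasing and convex. The \emph{height} $k_T$ of a tooth $T$ is the size of the downward jump of $g$ at its right end. It is $k$ for the first tooth and $4$ for the second.
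\end{Definition}

The tile of an admissible sector will be its net on $[0,x_*]\times[0,y_*]$. For type (0) we put $N=0$ and choose $x_*=y_*$ with $a(x_*,y_*)=4$. For types (1) and (2) we choose $x_*$ so that $a(x_*,\cdot)$ increases by exactly $4$ over the last tooth. We then put $N=\lfloor a(x_*,\ell)/2\rfloor$ and choose $y_*>\ell$ with
\begin{equation}\label{eq:area}
a(x_*,y_*)=2N+4 .
\end{equation}

\begin{Lemma}\label{lem:tile}
These choices are possible, $N\le47$, and $\theta\le\omega\le\omega_*$ on the tile.
\end{Lemma}

\begin{proof}
We enlarge the rectangle continuously. As long as $0<\omega<\pi$, the function $a$ increases in both variables, so $\omega\ge\theta$. The upper bounds below keep $\omega\le\omega_*$. Hence the process continues, and the quantities to be prescribed grow at least linearly.

For type (0) we have $\omega\le5\theta$. For type (1) we have $N=2$ and $\omega\le105\,\theta$.

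For type (2), put $\ell_2=\ell-\ell_1$, $a_1(x)=a(x,\ell_1)$ and $a_2(x)=a(x,\ell)-a_1(x)$. By \eqref{eq:slope}, the mean slopes of the two teeth satisfy $(5-m)/\ell_2\le3(m+1)/\ell_1$. So $\ell_2\ge\ell_1/6$. While $a_1\le92$ and $a_2\le4$, we have $\omega\le195\,\theta$ for $y\le\ell$. Moreover $\omega\le\theta(k+m+a_1)$ over the first tooth, and $\omega\ge\theta(m+a_1)$ over the second. Since $\sin p/\sin q\ge p/q$ for $0<p\le q\le\pi/2$, it follows that
\[
a_2'\ge\frac{\ell_2}{\ell_1}\,\frac{m+a_1}{k+m+a_1}\,a_1'\ge\frac16\,\frac{1+a_1}{101+a_1}\,a_1' .
\]
If $a_1$ reached $92$ no later than $a_2$ reached $4$, integration would give
\[
4\ge a_2\ge\frac16\Bigl(92-100\log\frac{193}{101}\Bigr)>\frac{27}{6},
\]
which is false. So $x_*$ exists, $a(x_*,\ell)<96$ and $N\le47$. For $\ell\le y\le y_*$ we have $\omega\le(2N+5)\theta\le99\,\theta$.
\end{proof}

\subsection{Subdivision of admissible sectors}\label{subsc:subdiv}
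In this subsection we place branch points on the edge $x=x_*$ of the tile, and show that the resulting children are admissible.

Put $\tilde g(y)=\omega(x_*,y)/\theta=g(y)+a(x_*,y)$. It has the same jumps as $g$, and it is strictly increasing between them. For a tooth $T$ with right end $b$, put $n_T=\lfloor(\tilde g(b)-1)/2\rfloor$, so that
\begin{equation}\label{eq:rem}
1\le\tilde g(b)-2n_T<3 .
\end{equation}
For the last tooth, $n_T=N$. Let $n_T^-=0$ if $T$ is the first tooth, and let $n_T^-=n_{T'}$ if $T$ follows the tooth $T'$. We define \emph{cuts} $y_i$ in the interior of $T$ by
\begin{equation}\label{eq:cuts}
\tilde g(y_i)=k_T-1+2i,\qquad n_T^-<i\le n_T .
\end{equation}
These points exist. Indeed, $\tilde g(b-)\ge k_T+1+2n_T$ by \eqref{eq:rem}. At the left end of $T$,
\begin{equation}\label{eq:left}
\tilde g\le k_T-1+2n_T^- ,
\end{equation}
by Definition \ref{def:adm} for the first tooth and by \eqref{eq:rem} for the second.

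The last tooth contains at least one cut. For type (1) this holds because $N=2$. For type (2) it holds because $\tilde g(\ell)-\tilde g(\ell_1)=5-m>2$. We also put $y_0=0$ and $y_{N+1}=y_*$. By \eqref{eq:area}, $\tilde g(y_{N+1})=2N+5$.

Let $p_i=P(x_*,y_i)$, and let $e_i$ be the arc of the edge from $p_i$ to $p_{i+1}$. Let $\rho_i^j$ be the geodesic ray from $p_i$ which makes the angle $j\theta$ with $X$. It gets the colour of the $x$-curves if $j$ is even, and that of the $y$-curves if $j$ is odd. Note that $\rho_0^0=\gamma_1|_{[x_*,\infty)}$. The children of $S$ are the following sectors.
\begin{enumerate}
\item[(a)] For $0\le i\le N$, the sector $S_i$ with first side $\rho_i^{2i}$, whose second side is $e_i$ followed by $\rho_{i+1}^{2i+1}$.
\item[(b)] For $1\le i\le N$, the sector with sides $\rho_i^{2i-1}$ and $\rho_i^{2i}$. In addition, the three sectors with sides $\rho_{N+1}^{j}$ and $\rho_{N+1}^{j+1}$ for $j=2N+1,2N+2,2N+3$.
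\item[(c)] The sector $S_{\rm top}$ with first side $\gamma_2|_{[y_*,\infty)}$, whose second side is the edge $y=y_*$ of the tile followed by $\rho_{N+1}^{2N+4}$.
\end{enumerate}
The sectors in (a) and (b) have the orientation of $S$, and $S_{\rm top}$ has the opposite one. Apart from pieces of $\gamma_1$ and $\gamma_2$, each of the arcs and rays occurs twice on the right hand side of \eqref{eq:subdiv}, with the same colour and opposite signs. So this is a subdivision.

\begin{Lemma}\label{lem:children}
All children of an admissible sector are admissible.
\end{Lemma}

\begin{proof}
The edges of the tile are outward by Lemmas \ref{lem:outward} and \ref{lem:tile}. Each ray $\rho_i^j$ which was used starts between $X$ and $Y$, so it is outward as well. All first sides are geodesics, and the sectors in (b) are of type (0).

Formula \eqref{eq:profile} shows that $\omega$ increases with $x$, and that it increases with $y$ between the jumps of $g$. Since $\omega<\pi/2$, the same is true of $\sin\omega$. Hence $a(\cdot,y_*)$ is convex, and $\tilde g$ is convex between its jumps.

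The vector $Y$ is parallel along the edge $y=y_*$. So the profile of $S_{\rm top}$ is $1+a(\cdot,y_*)$ on $[0,x_*)$, and it is $1$ afterwards. This is type (1) with $k=2N+4\in[4,98]$.

The vector $X$ is parallel along the edge $x=x_*$. So the profile of $S_i$ is the function $\tilde g-2i$ on $[y_i,y_{i+1})$, followed by the constant $1$. Since the last tooth contains a cut, this interval contains at most one jump.

Suppose that it contains no jump. If $S$ is of type (0), the profile rises from $1$ to $5$. Otherwise the interval lies in a tooth $T$. By \eqref{eq:cuts}, the profile ends at $k_T+1$, and it starts either at $k_T-1$ or at $g(0)\in[1,k_T-1]$. In each case $S_i$ is of type (1).

Suppose that it contains the right end $b$ of a tooth $T$, so that $i=n_T$. Either $y_i$ is a cut in $T$, or $i=0$ and $T$ is the first tooth of a sector of type (2). In both cases the profile starts at $k_T-1$. It rises to $k_T+m'$ and then drops to $m'=\tilde g(b)-2i$, which lies in $[1,3)$ by \eqref{eq:rem}. The point $y_{i+1}$ is either $y_*$ or a cut in a tooth of height $4$, so the profile ends at $5$.

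It remains to verify \eqref{eq:slope} in this last case. Let $y_i<y'<b<y''<y_{i+1}$. We have $g'(y'')\le3g'(y')$, by \eqref{eq:slope} if $b=\ell_1$, and because $g'(y'')=0$ if $b=\ell$. The difference $\omega(x,y'')-\omega(x,y')$ increases with $x$. At $x=x_*$ it is at most $\theta\bigl(5-(k_T-1)\bigr)\le2\theta$. Since $\omega\ge\theta$, we obtain $\omega(x,y'')\le3\omega(x,y')$, and hence $\sin\omega(x,y'')\le3\sin\omega(x,y')$. Finally
\[
\tilde g'(y)=g'(y)+\frac1\theta\int_0^{x_*}\sin\omega(x,y)\,dx ,
\]
so $\tilde g'(y'')\le3\tilde g'(y')$. Thus $S_i$ is of type (2).
\end{proof}

\subsection{Exhaustion of the hyperbolic plane}\label{subsc:exhaust}
We start from the star of order $800$, whose sectors are of type (0), and subdivide indefinitely. Some tiles become very long and thin. In this subsection we show that they nevertheless do not accumulate.

\begin{Lemma}\label{lem:finite}
For each $\tau<\infty$, only finitely many of the sectors have their vertex in $D_\tau$.
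\end{Lemma}

\begin{proof}
If the vertex of a child is $P(x,y)$, we call $x+y$ the \emph{step} to this child. Every sector has finitely many children. By \eqref{eq:radius} and K\"onig's lemma, it suffices to show that the steps along any infinite line of descent have an infinite sum. Suppose that the sum is finite. Put $d=\sqrt{\theta/13}$. After discarding finitely many generations, all steps are less than $d$.

For type (0) we have $x_*^2\ge4\theta$, so every step from such a sector exceeds $d$. Hence type (0) does not occur. For the other types, let $\ell_*\le\ell$ be the length of the last tooth. The choice of $x_*$ gives
\begin{equation}\label{eq:thin}
x_*\ell\ge x_*\ell_*\ge4\theta=52d^2 .
\end{equation}
Let $y_i$ be a cut in the last tooth. The convex function $\tilde g$ rises by at most $104$ over this tooth. By \eqref{eq:cuts} and \eqref{eq:left}, it rises by at least $2$ before $y_i$. Therefore
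\begin{equation}\label{eq:yi}
y_i\ge\ell_*/52 .
\end{equation}
So $x_*y_i\ge d^2$, and the step $x_*+y_i$ to $S_i$ is at least $2d$. Such steps do not occur either.

Two kinds of steps remain. Let $\ell'$ denote the number $\ell$ of the child.
\begin{enumerate}
\item[(i)] The child is $S_i$ with $y_{i+1}<\ell$. Then $\ell'<\ell$, and the step is at least $x_*\ge52d^2/\ell$.
\item[(ii)] The child is $S_{\rm top}$. Then $\ell'=x_*$, and the step is $y_*>\ell$.
\end{enumerate}
If only steps (i) occurred from some point on, they would be bounded below. So there are infinitely many steps (ii). After the first of them all sectors are of type (1), and every step (i) has $i=0$.

Now a step (ii) requires $\ell<d$, and then $\ell'>52d$ by \eqref{eq:thin}. A step (i) requires $x_*<d$, hence $\ell>52d$, and then $\ell'=y_1>d$ by \eqref{eq:yi}. Thus after the first step (ii) we always have $\ell>d$. No further step (ii) is possible, which is a contradiction.
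\end{proof}

We arrive at the first main theorem.

\begin{Theorem}\label{thm:bounded}
There is an isometric immersion $f:H^2\to\R^3$ of class $C^{1,1}$ which is smooth outside a locally finite union of smooth arcs, and whose principal curvatures satisfy
\[
|\kappa_1|,\ |\kappa_2|\le\cot\frac{\pi}{800}<255 .
\]
In particular, its Gau{\ss} map is Lipschitz on all of $H^2$.
\end{Theorem}

\begin{proof}
On a sector and on its tile, the radius is at least that of the vertex. So Lemma \ref{lem:finite} gives condition (1) of Theorem \ref{thm:glue} with $\tau=\infty$, and hence condition (3). It also shows that a given compact set meets no sector of a sufficiently late generation. Summing \eqref{eq:subdiv} over the earlier generations gives condition (2). The bound follows from $\theta\le\omega<\pi/2$.
\end{proof}

\begin{Corollary}
The Gau{\ss}--Codazzi equations of the hyperbolic plane have a weak solution in $L^\infty(H^2)$. Hyperbolic disks of all radii have isometric $C^{1,1}$ immersions into $\R^3$ with one common bound on the principal curvatures.
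\end{Corollary}

\begin{Remark}
Six asymptotic curves meet at each of $p_1,\dots,p_N$, and eight meet at $p_{N+1}$. These points and $o$ are the branch points of the Gau{\ss} map. Hilbert's argument uses a single global Chebyshev net, so it does not apply.
\end{Remark}

\section{Proper isometric embeddings}\label{sc:Embedded}
In this section we construct the embedding, one annulus at a time. All sectors are now positively oriented. We put $\omega_*=\pi/4$, and we fix the width of the annuli to be $T=1/10$.

\subsection{Nets in polar coordinates}\label{subsc:polar}
In this subsection we study nets whose coordinate directions lie on opposite sides of the radial direction.

Put $e=J\partial_t$. Let $r$ and $s$ be the angles from $\partial_t$ to $X$ and to $Y$, so that $\omega=s-r$, $t_x=\cos r$ and $t_y=\cos s$. Since $\nabla_V\partial_t=\coth t\,\langle V,e\rangle e$, the equations \eqref{eq:net} read
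\begin{equation}\label{eq:rs}
r_y=-\coth t\,\sin s,\qquad s_x=-\coth t\,\sin r .
\end{equation}
Consequently
\begin{equation}\label{eq:Clairaut}
(\sinh t\,\sin r)_y=-\cosh t\,\sin\omega,\qquad(\sinh t\,\sin s)_x=\cosh t\,\sin\omega .
\end{equation}
Writing $\partial_t=(X\sin s-Y\sin r)/\sin\omega$, we find for the second fundamental form $\II=\langle JE\,\cdot,\cdot\rangle$ that
\begin{equation}\label{eq:II}
|\II(\partial_t,e)|=\frac{|\sin(r+s)|}{\sin\omega},\qquad|\II(\partial_t,\partial_t)|=\frac{2|\sin r\,\sin s|}{\sin\omega}.
\end{equation}
In particular, where $-\pi/4\le r\le0\le s\le\pi/4$ and $\omega>0$,
\begin{equation}\label{eq:IIbound}
|\II(\partial_t,e)|\le1,\qquad|\II(\partial_t,\partial_t)|\le2\min(|r|,|s|).
\end{equation}

\begin{Lemma}\label{lem:small}
For each $\tau>0$ there is a constant $C$ with the following property. Let the vertex of a sector have radius at least $\tau/2$, and put $r_0(x)=r(x,0)$, $s_0(y)=s(0,y)$. Suppose that
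\[
-\beta\le r_0\le0\le s_0\le\beta,\qquad r_0(0)<s_0(0),\qquad\int_0^1|r_0|\le\mu,\quad\int_0^1|s_0|\le\mu,
\]
where $\beta+C\mu<\pi/4$. Then on $[0,1]^2$
\[
|r-r_0|\le C\mu,\qquad|s-s_0|\le C\mu,\qquad r\le0\le s,\qquad\inf\omega>0 .
\]
\end{Lemma}

\begin{proof}
Put $\kappa=\coth(\tau/2)$ and $C=\kappa e^{2\kappa}$. Let $\phi(z)$ be the supremum of $|r-r_0|$ and $|s-s_0|$ over the part $x+y\le z$ of the square. As long as $|r|,|s|<\pi/2$ there, we have $t\ge\tau/2$. Then \eqref{eq:rs} gives $\phi(z)\le\kappa\mu+\kappa\int_0^z\phi$, and so $\phi(z)\le C\mu$ by Gronwall's inequality. This keeps $|r|,|s|<\pi/4$. By continuity the estimate holds on the whole square.

Suppose that $\omega\le0$ at some point of a closed cell. Take such a point with $x+y$ least. It is not the origin, and $\omega>0$ on the two coordinate segments which lead to it from the axes. By \eqref{eq:Clairaut} we have $r\le0\le s$ at this point, with at least one strict inequality. This contradicts $\omega\le0$. Hence $\inf\omega>0$, and \eqref{eq:Clairaut} gives $r\le0\le s$ everywhere.
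\end{proof}

\subsection{Extension over an annulus}\label{subsc:extend}
In this subsection we extend a surface from $D_\tau$ to $D_{\tau+T}$ in such a way that the images of the radial geodesics are almost straight.

\begin{Definition}
A sector is \emph{prepared at radius $\tau$} if it comes with a square $Q=[0,L]^2$ such that the following conditions hold.
\begin{enumerate}
\item[(P1)] $P|_Q$ is a tile on which $\sup|r|<\pi/4$ and $\sup|s|<\pi/4$.
\item[(P2)] $t(0,0)<\tau<\min\bigl(t(L,0),t(0,L)\bigr)$.
\item[(P3)] For some $\tau'<\tau$, both sides are radial rays in $\{t\ge\tau'\}$, and $r\le0\le s$ at all points of $Q$ where $t\ge\tau'$.
\end{enumerate}
A \emph{configuration of radius $\tau$} is obtained from the star of order $16$ by finitely many subdivisions, whose tiles are outward and lie in $\overline D_\tau$, such that all undivided sectors are prepared at radius $\tau$.
\end{Definition}

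For a prepared sector, the chain $\partial S-\partial(P|_Q)$ is supported in $\{t>\tau\}$. So Theorem \ref{thm:glue} applies to the tiles of the subdivisions together with the tiles $P|_Q$. Thus a configuration determines an isometric immersion $f$ of a neighbourhood of $\overline D_\tau$.

The star itself is a configuration of every small radius. Indeed, choose $L$ so small that $\pi/8\le\omega\le\pi/5$ on $Q$. Then the tile is outward by Lemma \ref{lem:outward}, and $r\le0\le s$ by \eqref{eq:Clairaut}. Since $s-r=\omega\le\pi/5$, the conditions hold for $0<\tau<L$.

\begin{Lemma}\label{lem:extend}
Given a configuration of radius $\tau$ and $\eta>0$, there is a configuration of radius $\tau+T$ which gives the same immersion on $D_\tau$, and such that for $\tau\le t\le\tau+T$
\begin{equation}\label{eq:extend}
|\II(\partial_t,e)|\le2,\qquad|\II(\partial_t,\partial_t)|\le
\begin{cases}2&\text{if }t<\tau+\eta,\\ \eta&\text{if }t\ge\tau+\eta.\end{cases}
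\end{equation}
\end{Lemma}

\begin{proof}
We subdivide each undivided sector $S$ once. The construction depends on two small numbers: we first choose $\mu>0$, and then $\delta>0$.

By (P1) and (P2), the set $\{t=\tau\}$ is a monotone arc in $Q$ which joins the two axes. Choose points $(x_i,y_i)$, $0\le i\le m$, on this arc, with $m\ge2$ and
\[
y_0=0,\qquad x_m=0,\qquad0<x_i-x_{i+1}\le\mu,\qquad0<y_{i+1}-y_i\le\mu .
\]
Put $p_i=P(x_i,y_i)$, and let $\rho_i$ be the radial ray from $p_i$. For $0<i<m$, let $\rho_i^\delta$ be the curve from $p_i$ which makes the constant angle $\delta$ with $\partial_t$ for a length $T/4$, and is radial afterwards. Put $\rho_0^\delta=\rho_0$.

The tile of the subdivision is the net on $\bigcup_{0<i<m}[0,x_i]\times[0,y_i]$. It lies in $\overline D_\tau$. The children are the following sectors.
\begin{enumerate}
\item[(a)] For $0\le i<m$, the sector $S_i$ with vertex $P(x_{i+1},y_i)$. Its first side is the $x$-curve to $p_i$, followed by $\rho_i^\delta$. Its second side is the $y$-curve to $p_{i+1}$, followed by $\rho_{i+1}$.
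\item[(b)] For $0<i<m$, the sector $M_i$ with first side $\rho_i$ and second side $\rho_i^\delta$.
\end{enumerate}
For $0<i<m$, the curve $\rho_i^\delta$ has the colour of the $x$-curves of $S$, and $\rho_i$ has that of the $y$-curves. The rays $\rho_0$ and $\rho_m$ are parts of the sides of $S$, by (P3). Hence \eqref{eq:subdiv} holds. Each child is given the square $[0,1]^2$.

Consider first $S_i$ with $\delta=0$. Its net agrees with that of $S$ on the small rectangle $[0,x_i-x_{i+1}]\times[0,y_{i+1}-y_i]$, on which $|t-\tau|\le\mu$. For small $\mu$, conditions (P1) and (P3) for $S$ show that Lemma \ref{lem:small} applies. So $S_i$ satisfies (P1), and \eqref{eq:IIbound} holds on its square. Outside the small rectangle, one of $r_0(x)$ and $s_0(y)$ vanishes. Hence $|\II(\partial_t,\partial_t)|\le2C\mu$ there. Fix $\mu$ so small that also $\mu<\min(\eta/2,T)$ and $2C\mu<\eta$. Then (P2) holds at radius $\tau+T$, because $t_x,t_y\ge1/\sqrt2$.

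The net and the angles $r,s$ depend continuously on $\delta$, uniformly on the square. Since $\inf\omega>0$ at $\delta=0$, conditions (P1), (P2) and the estimates \eqref{eq:extend} hold on $S_i$ for all small $\delta>0$, by \eqref{eq:II}. Moreover $\sin\omega\ge c_0$ for some $c_0>0$ independent of small $\delta$.

We verify (P3) with $\tau'=\tau+T/2$. The sides are radial for $t\ge\tau+T/4$. By \eqref{eq:Clairaut}, we have $s\ge0$ everywhere, and $r(x,y)\le0$ whenever $r_0(x)\le0$. For the remaining $x$ we have $r_0(x)=\delta$ and $t(x,0)\le\tau+T/4$. If $t(x,y)\ge\tau'$, then $y\ge T/4$, and \eqref{eq:Clairaut} gives
\[
\sinh t\,\sin r\le\sinh(\tau+T)\sin\delta-c_0T/4 .
\]
This is negative for small $\delta$.

For $M_i$ we have $r_0=0$, $0\le s_0\le\delta$ and $s_0(0)=\delta$. Lemma \ref{lem:small} gives $\inf\omega>0$, $r\le0\le s$ and $|r|\le C\delta$. So for small $\delta$ this sector is prepared at radius $\tau+T$, and \eqref{eq:extend} follows from \eqref{eq:IIbound}.

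Finally, the squares of the children meet $D_\tau$ only in the small rectangles, where the net has not changed. So the shape operator on $D_\tau$ is the same as before.
\end{proof}

\subsection{Embeddedness}\label{subsc:emb}
In this subsection we show that the extension does not create self-intersections when $\eta$ is small.

Let $f$ be the immersion of a configuration of radius $\tau$, and let $\nu$ be its unit normal. Put $v=df(\partial_t)$ and $w=df(e)$. These are locally Lipschitz away from $o$, and the Gau{\ss} formula gives
\begin{equation}\label{eq:Gauss}
\begin{gathered}
v_t=\II(\partial_t,\partial_t)\,\nu,\qquad w_t=\II(\partial_t,e)\,\nu,\\
v_\sigma=\cosh t\;w+\sinh t\;\II(\partial_t,e)\,\nu .
\end{gathered}
\end{equation}
The first two equations hold along almost every radial line, so the bounds obtained by integrating them hold along all radial lines. The third holds on every circle $t={\rm const}$ except at finitely many points, because the circles cross the edges of the cells transversally.

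We extend $f|_{\overline D_\tau}$ to a map $F:H^2\to\R^3$ by straight rays:
\[
F(t,\sigma)=f(\tau,\sigma)+(t-\tau)\,v(\tau,\sigma)\qquad\text{for }t\ge\tau .
\]
The configuration is called \emph{embedded} if both $F$ and $\sigma\mapsto v(\tau,\sigma)$ are injective. Add to $H^2$ the circle $t=\infty$. Then $G=F/(1+|F|)$ extends continuously to the resulting closed disk, with $G(\infty,\sigma)=v(\tau,\sigma)$. The configuration is embedded exactly when this extension is injective.

\begin{Lemma}\label{lem:embedded}
If a configuration of radius $\tau$ is embedded, then the configuration of Lemma \ref{lem:extend} is embedded for all sufficiently small $\eta$.
\end{Lemma}

\begin{proof}
Let $\tilde F$ and $\tilde G$ be the maps of the new configuration. We keep the letters $v$ and $w$ for the extended immersion. By \eqref{eq:extend} and \eqref{eq:Gauss},
\begin{equation}\label{eq:straight}
|\tilde F_t(t,\sigma)-v(\tau,\sigma)|\le3\eta\qquad\text{for }t\ge\tau .
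\end{equation}
Hence $|\tilde F-F|\le3\eta t$. Since $t/(1+|F|)$ is bounded, $\tilde G\to G$ uniformly as $\eta\to0$.

Suppose that, for a sequence $\eta\to0$, the map $\tilde G$ identifies two distinct points. As $G$ is injective, we may assume that both points converge to one point $(t_*,\sigma_*)$. We have $\tau\le t_*\le\infty$, because $\tilde G=G$ on $D_\tau$. Put $v_*=v(\tau,\sigma_*)$ and $w_*=w(\tau,\sigma_*)$. Choose $\varrho>0$ so small that $v$ and $w$ are within the angle $1/100$ of $v_*$ and $w_*$ on $W\cap\overline D_\tau$, where
\[
W=\{t>\tau-\varrho,\ |\sigma-\sigma_*|<\varrho\}.
\]
This set does not depend on $\eta$. We obtain a contradiction by showing that, for $3\eta\le1/100$, the map $\tilde F$ is injective on $W$ and $v(\tau+T,\cdot)$ is injective on $|\sigma-\sigma_*|<\varrho$.

By \eqref{eq:straight}, $|\tilde F_t-v_*|\le1/50$ on $W$. For $t\le\tau+T$ we have $\tilde F_\sigma=\sinh t\;w$. By \eqref{eq:extend} and \eqref{eq:Gauss}, this vector is within the angle $1/100+2T$ of $w_*$. On the circle $t=\tau+T$, the vector $v_\sigma$ is within the angle $\arctan2$ of $w$. For $t\ge\tau+T$, the vector $\tilde F_\sigma$ is a nonnegative combination of these vectors $w$ and $v_\sigma$. Now
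\[
1/100+2T+\arctan2<1.32,\qquad\cos1.32>1/5 .
\]
So $\langle v_\sigma,w_*\rangle>0$ on the circle $t=\tau+T$, which proves the claim about $v$. Moreover $\tilde F_\sigma$ is nonzero and orthogonal to $\tilde F_t$. Thus on $W$
\begin{align*}
\langle\tilde F_t,v_*\rangle&\ge\tfrac{49}{50},&|\langle\tilde F_t,w_*\rangle|&\le\tfrac1{50},\\
|\langle\tilde F_\sigma,v_*\rangle|&\le\tfrac1{50}|\tilde F_\sigma|,&\langle\tilde F_\sigma,w_*\rangle&\ge\tfrac15|\tilde F_\sigma| .
\end{align*}
Let two points of $W$ have the same image. Join them in $W$ by an arc of a circle, whose image has length $\Lambda$, followed by a radial segment of length $\Delta$. The $v_*$-component gives $49\Delta\le\Lambda$, and the $w_*$-component gives $10\Lambda\le\Delta$. Hence $\Lambda=\Delta=0$, and the points coincide.
\end{proof}

We can now prove the second main theorem.

\begin{Theorem}\label{thm:embedded}
For every $\varepsilon\in(0,1)$ there is a proper isometric embedding $f:H^2\to\R^3$ of class $C^{1,1}_{\rm loc}$ which is smooth outside a locally finite union of smooth arcs and satisfies
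\begin{equation}\label{eq:cone}
|f(t,\sigma)-t(\cos\sigma,\sin\sigma,0)|\le\varepsilon t .
\end{equation}
\end{Theorem}

\begin{proof}
Put $\iota(t,\sigma)=t(\cos\sigma,\sin\sigma,0)$. Regard the star of order $16$ as a configuration of a small radius $\tau_0$. Normalize its immersion so that it agrees with $\iota$ to first order at $o$. Since $df$ is Lipschitz near $o$, the equations \eqref{eq:Gauss} show that $F_t-\iota_t$ and $(F_\sigma-\iota_\sigma)/t$ are $O(\tau_0)$, uniformly on $H^2$. In other words, $F-\iota$ has Lipschitz constant $O(\tau_0)$ for the Euclidean metric $dt^2+t^2d\sigma^2$. So for small $\tau_0$ the map $F$ is bi-Lipschitz for this metric, and the configuration is embedded. We may also assume that $|v-\iota_t|\le\varepsilon/2$ on $\overline D_{\tau_0}$.

Apply Lemmas \ref{lem:extend} and \ref{lem:embedded} repeatedly, with numbers $\eta_n$ such that $\sum3\eta_n\le\varepsilon/2$. We obtain embedded configurations of radii $\tau_0+nT$, whose immersions extend one another. They define an injective isometric immersion $f$ of $H^2$ with the stated regularity. By \eqref{eq:straight}, $|f_t-\iota_t|\le\varepsilon$, and this gives \eqref{eq:cone}. In particular $|f|\ge(1-\varepsilon)t$. So $f$ is proper, and hence an embedding.
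\end{proof}

\begin{Remark}
The two theorems concern different surfaces. We do not claim that the immersion of Theorem \ref{thm:bounded} is injective, and the proof of Theorem \ref{thm:embedded} gives no uniform bound on the principal curvatures. We do not know whether both properties can hold at once. We have not tried to optimize the constant $255$.
\end{Remark}

\appendix
\section{Basic results for Chebyshev nets and surfaces}\label{sc:App}

\subsection{The Goursat problem}
In this subsection we recall the classical construction of a Chebyshev net from two curves, allowing corners.

\begin{Theorem}\label{thm:Goursat}
Each sector has a unique net $P$, continuous and smooth on each cell, with the given sides and satisfying \eqref{eq:net}. It satisfies \eqref{eq:Haz}. Its restriction to $[0,x]\times[0,y]$ depends only on $\gamma_1|_{[0,x]}$ and $\gamma_2|_{[0,y]}$. If the break points are fixed, then $P$, $X$ and $Y$ depend continuously on the sides and their tangent vectors, uniformly on compact sets.
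\end{Theorem}

\begin{proof}
Transport a unit vector at the vertex parallelly along both sides. Let $p(x)$ and $q(y)$ be the angles from it to $\dot\gamma_1$ and $\dot\gamma_2$. Since the sine is globally Lipschitz, Picard iteration gives a unique continuous solution of
\[
A(x,y)=\int_0^x\!\!\int_0^y\sin\bigl(q(y')-p(x')+A(x',y')\bigr)\,dy'\,dx' .
\]
It depends continuously on $p$ and $q$, and differentiation of the equation shows that it is smooth on each cell. Put $\omega=q-p+A$ and
\[
\psi=-A_x\,dx,\qquad\zeta=e^{ip}\,dx+e^{i(q+A)}\,dy .
\]
Then $d\zeta+i\psi\wedge\zeta=0$ and $d\psi=\sin\omega\,dx\wedge dy=\frac i2\zeta\wedge\bar\zeta$. These are the structure equations of $H^2$. Equivalently, the form
\[
\alpha=\frac12\begin{pmatrix}i\psi&\zeta\\ \bar\zeta&-i\psi\end{pmatrix},
\]
which takes values in $\mathfrak{su}(1,1)$, is flat on each cell. Its tangential part is continuous across the edges of the cells. So it integrates to a continuous moving frame along a map $P$ into $H^2$, with coframe $\zeta$ and connection form $\psi$. The formulas for $\psi$ and $\zeta$ give \eqref{eq:net}. On the axes $A=0$ and the frame is parallel, so $P$ has the given sides.

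Conversely, given a net, transport the unit vector along $\gamma_1$ and then along the $y$-curves. The resulting frame has the above $\psi$ and $\zeta$, where $A$ solves the same integral equation. This proves uniqueness.
\end{proof}

\begin{Remark}
The form
\[
\alpha_\lambda=\frac12\begin{pmatrix}i\psi&\lambda^{-1}e^{ip}dx-\lambda e^{i(q+A)}dy\\ -\lambda^{-1}e^{-ip}dx+\lambda e^{-i(q+A)}dy&-i\psi\end{pmatrix}
\]
is flat for all $\lambda\in\mathbb C^*$, and it takes values in $\mathfrak{su}(2)$ for real $\lambda$. Up to a diagonal gauge, it is the Maurer--Cartan form of an extended framing of type $(S,3)$ in \cite{Kob}. At $\lambda=-i$ it is conjugate to $\alpha$ by a constant diagonal matrix. Thus one extended framing gives the surface in $\R^3$ at a real value of the spectral parameter, and the tile in $H^2$ at an imaginary value.
\end{Remark}

\subsection{The fundamental theorem of surface theory}
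We quote the following version of Bonnet's theorem.

\begin{Theorem}[\cite{Mardare}]\label{thm:Mardare}
Let a connected and simply connected open subset of $\R^2$ carry a Riemannian metric of class $W^{1,\infty}_{\rm loc}$ and a symmetric $2$-tensor of class $L^\infty_{\rm loc}$. Suppose that they satisfy the Gau{\ss} and Codazzi equations in the sense of distributions. Then they are the first and second fundamental forms of an immersion into $\R^3$ of class $W^{2,\infty}_{\rm loc}=C^{1,1}_{\rm loc}$, which is unique up to a rigid motion.
\end{Theorem}

By the Gau{\ss} and Weingarten formulas, the immersion is smooth wherever both tensors are smooth.

\end{document}
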